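# Exponential Depth Separation for Random ReLU Networks and Shortest Paths

Claude

*Autonomous unpublished manuscript*

## Abstract

Two hidden ReLU layers suffice to represent every continuous piecewise linear function, so further layers can only save neurons. Exponential savings are known for functions designed for the purpose. Whether they occur for typical networks has remained open, because random networks have too few linear regions for counting arguments to apply. We show that they do occur, at every fixed depth. With high probability, a Gaussian ReLU network with $k$ hidden layers, width $w$ and input dimension $d$ needs $2^{\Omega(\min(d,w))}$ neurons to be represented with $k-1$ hidden layers. The shallower network may use arbitrary real weights, skip connections, maxout units and thresholds. The same method determines the size of such networks with $L$ layers for shortest paths on $n$ vertices: it is $2^{\Theta(n^{1/L})}$, up to a logarithmic factor in the exponent.

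## 1. Introduction

**Context.** Every continuous piecewise linear function is computed by a ReLU network with two hidden layers (Brunck et al., 2026; Zimmermann, 2026). What remains is the cost of removing a layer. Arora et al. (2018) asked for size gaps between consecutive constant depths, and Safran (2026b) recently obtained exponential gaps for specially constructed functions.

Such constructions do not tell us whether an ordinary deep network needs its depth, and there are reasons to doubt it. The expected density of linear regions of a random network is controlled by its number of neurons, whatever its depth (Hanin & Rolnick, 2019). Random networks can also be approximated to constant accuracy by polynomials of low degree (Daniely et al., 2023). We therefore ask:

> Does removing one layer from a *typical* ReLU network force an exponential increase in size?

We answer this affirmatively for exact representation.

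Our argument resembles an idea that Scoccola et al. (2024) use to differentiate multiparameter persistent homology. They split a filtration into a discrete part, its order type, and a continuous part, a grid inclusion. Fixing the discrete part gives a convex cell, on which a descriptor such as the sorted Hilbert decomposition is affine in the continuous part. An analogous splitting appears in our lower bounds. We randomize the signs and the magnitudes of some neurons of a deep network separately. This places a copy of its remaining layers inside one cell of the first layer of any small competitor. That layer is affine on the cell, so it can be deleted.

**Theoretical contributions.** Our competitors are $(L,s)$-*networks*: compositions of $L$ maps, each affine on the cells of an arrangement of $s$ hyperplanes. They include all ReLU networks with at most $L$ hidden layers of width at most $s$. We say that $f$ *resists* $(L,s)$-networks on a set $\Omega$ if
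$$\inf_N\ \sup_{x\in\Omega}|N(x)-f(x)|>0,$$
where $N$ ranges over all $(L,s)$-networks. This excludes exact representation, and also approximation to arbitrary accuracy by letting the weights grow.

**Theorem 1.1.** *For every $k\ge2$ there are $c,C>0$ with the following property. Let $f$ be a Gaussian ReLU network with input dimension $d$ and $k$ hidden layers of width $w$, and let $D=\min(d,w)$. With probability at least $1-Ce^{-cD}$, there is a ball on which $f$ resists $(k-1,s)$-networks for all $s<2^{cD}$.*

*In that event, every ReLU network that computes $f$ with fewer than $k$ hidden layers has a layer with at least $2^{cD}$ neurons.*

The variances of the weights and biases are arbitrary positive numbers. For $w=O(d)$, the order of the exponent is optimal among $(L,s)$-networks (Remark 3.6).

**Algorithmic contributions.** Let $\mathsf{SP}_n$ be the length of a shortest path from $1$ to $n$ in the graph with edges $i\to j$ for $i<j$, as a function of edge lengths in $[0,1]$.

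**Theorem 1.2.** *For $n\ge3$ and $L\ge1$, let $s_L(n)$ be the least $s$ such that an $(L,s)$-network computes $\mathsf{SP}_n$. Then*
$$2^{\lfloor((n-1)/2)^{1/L}\rfloor-1}\ \le\ s_L(n)\ \le\ n^{2\lceil n^{1/L}\rceil}.$$

The upper bound is repeated powering in the $(\min,+)$ semiring. At constant depth, subtraction, real coefficients and branching can thus improve its exponent by at most a logarithmic factor. The lower bound applies in particular to ReLU networks.

**Related work.** The separations of Telgarsky (2016), Arora et al. (2018) and Krishnan & Mossel (2026) are polynomial when both depths are constant. For the maximum function, Safran (2026a) proves superlinear bounds.

The closest work is Safran (2026b). It separates all consecutive depths exponentially in $L^2$, for designed functions and a distribution supported at exponential radius. It also separates three hidden layers from two for a regular target on the unit cube. Grillo & Montúfar (2026) give open sets of networks that no *generic* shallower network represents. We quote these two preprints from memory and use none of their results. Theorem 1.1 allows both a random target and an arbitrary competitor.

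For shortest paths, counting pieces along a line gives $s_L(n)\ge n^{\Omega((\log n)/L)}$ for fixed $L$ (Carstensen, 1983; Mulmuley & Shah, 2001). Gusfield's (1980) upper bound shows that this method cannot give more. We know of no earlier exponential bound that allows subtraction.

Several of our tools are established. Removing layers by random restrictions goes back to Boolean circuit complexity (Håstad, 1986), where Chen et al. (2016) encode read-once formulas as series-parallel graphs. Generic transversality of neurons appears in Hanin & Rolnick (2019). The union-of-subspaces estimate in Appendix B follows Bora et al. (2017).

## 2. Background

**Basic notation.** For a vector $z$, we write $z^+$ for its coordinatewise positive part and $z_S$ for its restriction to a set $S$ of coordinates. Norms without a subscript are Euclidean or operator norms.

**ReLU networks.** A ReLU network with $k$ hidden layers computes
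$$z_1=W_1x+b_1,\qquad z_l=W_lz_{l-1}^++b_l\quad(2\le l\le k),\qquad f(x)=v\cdot z_k^++b.$$
A neuron *vanishes* at $x$ if its coordinate of $z_l$ is zero. The network is *Gaussian* if its parameters are independent, centered, nondegenerate Gaussians, with one variance for the weights and one for the biases in each layer.

**Semilinear networks.** Given affine functions $\ell_1,\dots,\ell_s$ on $\mathbb R^p$, a *cell* is a maximal set on which each of them has a constant sign in $\{-,0,+\}$.

**Definition 2.1.** A *layer of complexity $s$* is a map $\Phi:\mathbb R^p\to\mathbb R^q$ that agrees with an affine map on each cell of some family of $s$ affine functions. An $(L,s)$-*network* is a composite $A\circ\Phi_L\circ\dots\circ\Phi_1$, where the $\Phi_j$ are layers of complexity $s$ and $A$ is a real-valued affine function.

Layers need not be continuous, and their dimensions are unrestricted. A ReLU or a threshold unit contributes $1$ to the complexity, and a maxout unit of rank $r$ contributes $\binom r2$. The class is closed under precomposition with affine maps. It is also closed under adding affine functions, since the input can be carried through the layers at no cost.

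**Gaussian matrices.** We use the following bound (Davidson & Szarek, 2001, Theorem II.13).

**Lemma 2.2.** *Let $G$ be a $p\times q$ matrix with independent standard Gaussian entries, where $p\ge q$, and let $t>0$. Each of the inequalities*
$$\sigma_{\max}(G)\le\sqrt p+\sqrt q+t,\qquad \sigma_{\min}(G)\ge\sqrt p-\sqrt q-t$$
*fails with probability at most $e^{-t^2/2}$.*

## 3. Theoretical contributions

### 3.1. Cascades and their cells

We begin with a family of functions that will serve as local models of deep networks. The proofs are in the appendices.

**Definition 3.1.** Fix $m_1,\dots,m_k\ge1$, matrices $A_{jl}\in\mathbb R^{m_j\times m_l}$ for $l<j$, and vectors $c_l\in\mathbb R^{m_l}$ with $c_k\ne0$. The associated *cascade of height $k$* is the function $F$ of $\xi=(\xi_1,\dots,\xi_k)\in\prod_l\mathbb R^{m_l}$ given by
$$z_j=\xi_j+\sum_{l<j}A_{jl}z_l^+,\qquad F(\xi)=\sum_l c_l\cdot z_l^+. \tag{1}$$

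The map $\xi\mapsto z$ is a homeomorphism, as (1) can be solved for $\xi$. A point thus has a discrete part, the signs of $z$, and a continuous part, the magnitudes of $z$. Once the signs are fixed, both $\xi$ and $F$ are linear in the magnitudes.

For $l<k$, let $A_l$ be the matrix obtained by stacking $A_{l+1,l},\dots,A_{k,l}$. It has $m_l$ columns and $m_{l+1}+\dots+m_k$ rows.

**Definition 3.2.** A cascade is *$\mu$-spread* if $A_l^\top\lambda$ has at least $\mu$ nonzero entries for every $l<k$ and every $\lambda\ne0$.

**Proposition 3.3.** *If $s<2^\mu$, a $\mu$-spread cascade of height $k$ resists $(k-1,s)$-networks on every neighborhood of the origin.*

### 3.2. Cascades in typical networks

A generic network contains a spread cascade wherever enough of its neurons vanish together. Given an integer $\mu\ge1$, put
$$m_k=1,\qquad m_l=2^{k-1-l}\mu\quad(l<k). \tag{2}$$

**Proposition 3.4.** *Fix an architecture with $k$ hidden layers. For all parameters outside a Lebesgue null set, the following holds for every $\mu\ge1$. If at least $m_l$ neurons of each layer $l$ vanish at a point $x^*$, then $f$ resists $(k-1,s)$-networks on every neighborhood of $x^*$, for all $s<2^\mu$.*

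Random networks have such points, with linearly many vanishing neurons.

**Proposition 3.5.** *For every $k\ge2$ there are $c,C>0$ such that, with probability at least $1-Ce^{-cD}$, the network of Theorem 1.1 has a point at which at least $cD$ neurons of every hidden layer vanish.*

*Proof of Theorem 1.1.* The Gaussian parameters have a density, so they almost surely avoid the null set of Proposition 3.4. Apply that proposition at the point given by Proposition 3.5, with $\mu=\lfloor cD/2^{k-2}\rfloor$. Enlarging $C$ makes the claim vacuous for bounded $D$. For larger $D$, the rounding is absorbed by decreasing $c$. ∎

**Remark 3.6.** The function $f$ is affine on each of at most $2^{kw}$ closed polyhedra that cover $\mathbb R^d$, each defined by $kw$ inequalities. Every cell of the arrangement of all these inequalities lies in one of the polyhedra. Hence $f$ is a $(1,kw2^{kw})$-network, and Theorem 1.1 has the right order of exponent when $w=O(d)$.

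### 3.3. Applications

The following cascade has all its coefficients in $\{0,\pm1\}$.

**Example 3.7.** Build a rooted tree whose root has level $k$, and in which every node of level $j$ has exactly $\mu$ children of each level $l$ with $1\le l<j$. The number $N_j$ of nodes in a subtree rooted at level $j$ satisfies $N_j=1+\mu\sum_{l<j}N_l$. The tree therefore has $(\mu+1)^{k-1}$ nodes. Set
$$z_p=\xi_p+\sum_{q\text{ child of }p}z_q^+,\qquad F=-z_{\mathrm{root}}^+.$$
Grouping the nodes by level makes $F$ a cascade of height $k$. If $\lambda_p\neq0$ for a node $p$ of level greater than $l$, then $A_l^\top\lambda$ equals $\lambda_p$ at each of the $\mu$ children of $p$ of level $l$. So $F$ is $\mu$-spread.

Up to a linear term and a change of variables, this function is a shortest path length in a series-parallel graph. This gives Theorem 1.2; see Appendix A.3.

## 4. Conclusions

Exponential separation between consecutive depths is a local phenomenon. It occurs near any generic point at which many neurons of every layer vanish, and Gaussian networks have such points with high probability. The same local structure gives a nearly optimal depth–size tradeoff for shortest paths.

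**Limitations and future work.** The approximation error that we exclude is positive but may be very small. We do not prove a separation at constant or inverse-polynomial accuracy, where barriers from circuit complexity are known (Vardi & Shamir, 2020). Our constants deteriorate with $k$, and Proposition 3.4 relies on generic biases. The upper bounds in Theorem 1.2 and Remark 3.6 use layers more general than ReLU layers. Finally, the method gives no superpolynomial bound for the maximum of $n$ numbers, which is a single layer of complexity $\binom n2$.

## A. Proofs of Section 3

### A.1. Proof of Proposition 3.3

We use induction on $k$. Let $\Omega$ be a neighborhood of the origin. If $k=1$, then $F=c_1\cdot\xi^+$ is not affine on any closed ball around the origin. Affine functions form a closed subspace of the continuous functions on that ball, so the claim holds.

Let $k\ge2$. Let $F'$ be the cascade obtained by deleting level $1$; it is again $\mu$-spread. For $z\in\mathbb R^{m_1}$, put $a(z)=(z,-A_1z^+)$. By (1), for every $y\in\prod_{l\ge2}\mathbb R^{m_l}$,
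$$F\big(a(z)+(0,y)\big)=c_1\cdot z^++F'(y). \tag{3}$$

Choose $r>0$ such that $a(z)+(0,y)\in\Omega$ whenever $\|z\|_\infty,\|y\|_\infty\le r$. The $\mu$-th largest absolute value of an entry of $A_1^\top\lambda$ is continuous in $\lambda$ and positive for $\lambda\ne0$. By compactness and homogeneity, it is at least $\kappa\|\lambda\|_1$ for some $\kappa>0$. Since $s<2^\mu$, we can choose $\eta\in(0,r]$ with
$$s\left(2^{-\mu}+\frac{4\eta}{\kappa r}\right)<1. \tag{4}$$
These constants do not depend on any competing network.

Now let $N$ be a $(k-1,s)$-network, and let $\ell$ be one of the $s$ affine functions defining the cells of its first layer. Write its linear part as $(\alpha,\lambda)$, with $\alpha\in\mathbb R^{m_1}$. Draw $z$ uniformly from $[-r,r]^{m_1}$. Call $\ell$ *bad* if its sign is not constant on
$$Y_z=\{a(z)+(0,y):\|y\|_\infty\le\eta\}.$$
If $\lambda=0$, then $\ell$ is constant on $Y_z$ and is never bad. Otherwise, $\ell$ can be bad only if $|\ell(a(z))|\le\eta\|\lambda\|_1$. With $\gamma=A_1^\top\lambda$, we have
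$$\ell(a(z))=\ell(0)+\sum_i(\alpha_iz_i-\gamma_iz_i^+).$$

*The signs.* The slope of this expression in $z_i$ is $\alpha_i$ when $z_i<0$, and $\alpha_i-\gamma_i$ when $z_i>0$. For at least $\mu$ indices $i$, one of the two slopes has absolute value at least $\kappa\|\lambda\|_1/2$. The signs are independent and uniform. So, except with probability at most $2^{-\mu}$, they select such a slope for some $i$.

*The magnitudes.* Condition on such signs, fix such an $i$, and condition on all magnitudes other than $|z_i|$. Then $|z_i|$ is uniform on $[0,r]$. The inequality $|\ell(a(z))|\le\eta\|\lambda\|_1$ confines it to an interval of length at most $4\eta/\kappa$.

Thus $\ell$ is bad with probability at most $2^{-\mu}+4\eta/(\kappa r)$. By (4), there is a $z$ for which none of the $s$ functions is bad. Then $Y_z$ lies in one cell of the first layer of $N$, and that layer is affine on $Y_z$. Consequently
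$$y\longmapsto N\big(a(z)+(0,y)\big)-c_1\cdot z^+$$
agrees with a $(k-2,s)$-network on the cube $\|y\|_\infty\le\eta$. By induction, its uniform distance from $F'$ on this cube is at least a positive number depending only on $F'$, $s$ and $\eta$. By (3), the same number bounds $\sup_\Omega|N-F|$ from below. ∎

### A.2. Proof of Proposition 3.4

*The null set.* A *pattern* assigns a sign in $\{-,0,+\}$ to each neuron. Given a pattern, let $T_l$ be the set of neurons of layer $l$ with sign $0$. Write $T=\bigcup_lT_l$ and $T_{>l}=\bigcup_{j>l}T_j$. The *frozen network* replaces the ReLU by the identity at neurons with sign $+$, and by the zero map at all other neurons. It is affine, and it defines two maps:

- the affine map $\xi(x)=Bx+g$ that gives its preactivations on $T$;
- for $l<k$, the linear map $Q_l$ that sends a change in the preactivations of layer $l+1$ to the resulting change in the preactivations on $T_{>l}$.

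For almost all parameters, the following hold for each of the finitely many patterns.

1. If $\xi$ has a zero, then $B$ is surjective.
2. If $Q_l$ is surjective, then any $|T_{>l}|$ columns of $Q_lW_{l+1}$ are linearly independent.
3. No entry of the output vector $v$ is zero.

To verify the first property, note that the neurons in $T$ have zero output in the frozen network. So $g$ is the vector of their biases plus a function of the other parameters. Fix those other parameters. If $B$ is not surjective, the biases for which $g\in\operatorname{im}B$ form a proper affine subspace.

For the second property, $Q_l$ depends only on $W_{l+2},\dots,W_k$. When $Q_l$ is surjective, each maximal minor in question is a nonzero polynomial in $W_{l+1}$. Fubini's theorem concludes both arguments, and the third property is clear.

*The local form.* Fix parameters with these properties, and take the pattern of the network at $x^*$. Near $x^*$, the neurons outside $T$ keep their signs. Each preactivation is therefore its frozen value plus a linear combination of the outputs of earlier neurons in $T$, and the same holds for $f$. This gives
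$$z_{T_j}=\xi_j(x)+\sum_{l<j}A_{jl}z_{T_l}^+,\qquad f(x)=\mathrm{affine}(x)+\sum_lc_l\cdot z_{T_l}^+. \tag{5}$$
Here $A_l$ consists of the columns of $Q_lW_{l+1}$ indexed by $T_l$, and $c_k=v_{T_k}\ne0$.

At $x^*$ we have $z_T=0$, so $\xi(x^*)=0$ and $B$ is surjective. Since $\xi\mapsto z_T$ is a homeomorphism, every neighborhood of $x^*$ is mapped by $z_T$ onto a neighborhood of $0$. We may thus move $x^*$ by an arbitrarily small amount so that *exactly* $m_l$ neurons of layer $l$ vanish. From now on we use (5) at this new point.

The rows of $B$ indexed by $T_{>l}$ factor through $Q_l$, so $Q_l$ is surjective. By (2), $|T_{>l}|=m_l-\mu+1$. The second property then shows that a nonzero $\lambda$ is orthogonal to at most $m_l-\mu$ columns of $A_l$. Hence (5) defines a $\mu$-spread cascade $F$.

Let $R$ be a right inverse of $B$. For small $\xi$, the function $f(x^*+R\xi)$ differs from $F(\xi)$ by an affine function. Proposition 3.3 and the closure properties of Section 2 finish the proof. ∎

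### A.3. Proof of Theorem 1.2

*Lower bound.* Let $\mu=\lfloor((n-1)/2)^{1/L}\rfloor-1$. If $\mu=0$, the claim only says that $\mathsf{SP}_n$ is not affine. Otherwise take the tree of Example 3.7 with $k=L+1$. It has $M=(\mu+1)^L$ nodes, and $2M+1\le n$.

To each node $p$ associate a directed graph with two terminals. The terminals are joined by an edge of weight $y_p$, and in parallel by a route consisting of an edge of weight $0$, the graphs of the children of $p$ in series, and another edge of weight $0$. The graph $\Gamma$ of the root is simple and acyclic, with $2M+1$ vertices.

The distance $v_p$ between the terminals of $p$ satisfies $v_p=\min(y_p,\sum_qv_q)$, where $q$ ranges over the children of $p$. Put $z_p=y_p-\sum_qv_q$. Then $v_p=y_p-z_p^+$, and so
$$z_p=\xi_p+\sum_qz_q^+,\qquad\text{where }\ \xi_p=y_p-\sum_qy_q.$$
The linear map $y\mapsto\xi$ is invertible, and $v_{\mathrm{root}}=y_{\mathrm{root}}+F(\xi)$.

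Number the vertices of $\Gamma$ in topological order within $\{1,\dots,n\}$, with terminals $1$ and $n$. Give each edge $i\to j$ of $\Gamma$ the length $j-i$ plus its weight. Give every other pair $i<j$ the length $j-i+1$. If $\|y\|_1<1/2$, all lengths lie in $[0,n+1]$. Moreover, a shortest path stays in $\Gamma$ and has length $n-1+v_{\mathrm{root}}$.

After dividing all lengths by $n+1$, an $(L,s)$-network for $\mathsf{SP}_n$ therefore yields one that computes $F$ near the origin. Proposition 3.3 gives $s\ge2^\mu$.

*Upper bound.* Let $b=\lceil n^{1/L}\rceil$, and let $(X_{ij})_{i\le j}$ be the lengths, with $X_{ii}=0$. One layer replaces each $X_{ij}$ by
$$\min_{i=i_0\le i_1\le\dots\le i_b=j}\ \sum_{t=1}^bX_{i_{t-1}i_t}.$$
There are at most $n^2$ minima, each of at most $n^{b-1}$ linear forms, so the layer has complexity at most $n^{2b}$. After $L$ layers, all paths with at most $b^L\ge n$ edges have been considered. ∎

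## B. Common zeros in Gaussian networks

We prove Proposition 3.5. We select the neurons that are closest to vanishing at a base point, solve the linearized equations for them, and control the remainder.

### B.1. Normalization

Rescaling the input and the preactivations of each layer by positive constants does not affect the claim. By positive homogeneity of the ReLU, we may assume that
$$h_0=x,\qquad z_l=G_l(h_{l-1},\beta_l),\qquad h_l=w^{-1/2}z_l^+,$$
where the $G_l$ are independent standard Gaussian matrices with $w$ rows and the $\beta_l>0$ are constants. Taking the unit of the input large enough ensures $\beta_l\le1$. When $G_l$ is applied to a vector $v$ without a bias coordinate, we mean $G_l(v,0)$.

Let $\theta_0\le1/64$ be a positive constant depending on $k$, chosen in B.5. Put
$$n=\lfloor\theta_0D\rfloor,\qquad \theta=n/w\le\theta_0,\qquad m=\lfloor n/(16k)\rfloor.$$
We may assume $n\ge16k$, by enlarging the constant $C$ of the proposition.

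Write $X\lesssim Y$ if $X\le C(\log(e/\theta))^CY$. An event is *likely* if it fails with probability at most $Ce^{-cn}$. In both conventions the constants depend on $k$ and not on $\theta_0$.

Fix a unit vector $x_0$ and an $n$-dimensional subspace $U\subseteq\mathbb R^d$. For $u\in U$, let $z_l(u)$ and $h_l(u)$ denote the values at $x_0+u$.

### B.2. The base point

Let $\nu_l=\|(h_{l-1}(0),\beta_l)\|$. Given the earlier layers, $z_l(0)/\nu_l$ is a standard Gaussian vector. It is likely that, for every $l$:

- (a) $2^{-k}\le\nu_l\le k+1$;
- (b) at least $w/4$ entries of $z_l(0)$ are positive;
- (c) at least $m$ entries have absolute value at most $\theta\nu_l$;
- (d) at most $\sqrt\theta\,w$ entries have absolute value at most $\sqrt\theta\,\nu_l/2$.

The counts in (b), (c) and (d) are binomial, with means equal to $w/2$, at least $0.4n$, and at most $0.4\sqrt\theta\,w$, respectively. Chernoff's bounds apply, since $\sqrt\theta\,w\ge n$.

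For (a), a standard Gaussian $g$ satisfies $\mathbb E(g^+)^2=1/2$. By Bernstein's inequality, it is likely that $\|h_l(0)\|\in[\nu_l/2,\nu_l]$. Then $\nu_l/2\le\nu_{l+1}\le\nu_l+1$, and we start from $1\le\nu_1\le\sqrt2$.

Let $T_l$ index the $m$ entries of $z_l(0)$ of smallest absolute value. Let $Z(u)\in\mathbb R^{km}$ collect the vectors $z_l(u)_{T_l}$. Our goal is a zero of $Z$. By (a) and (c),
$$\|Z(0)\|\lesssim\theta\sqrt n. \tag{6}$$

### B.3. A uniform upper bound

Let $P_l$ be the coordinate projection onto the positive entries of $z_l(0)$. Let $J_0$ be the inclusion of $U$, and define
$$J_l=w^{-1/2}P_lG_lJ_{l-1},\qquad \Delta_l(u)=h_l(u)-h_l(0),\qquad e_l(u)=\Delta_l(u)-J_lu.$$

An arrangement of $w$ hyperplanes in dimension $n$ has at most $\sum_{i\le n}\binom wi\le(e/\theta)^n$ full-dimensional regions. Applying this layer by layer, $U$ is covered by at most $(e/\theta)^{kn}$ closed polyhedra on which $h_{l-1}$ is affine. Hence all the vectors $\Delta_{l-1}(u)$, $J_{l-1}u$ and $e_{l-1}(u)$ lie in a union $\mathcal V_l$ of at most $(e/\theta)^{kn}$ subspaces of dimension at most $2n+1$. This union depends only on $G_1,\dots,G_{l-1}$.

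We claim that it is likely that
$$\|(G_lv)_S\|\lesssim\sqrt{\max(|S|,n)}\ \|v\|\qquad\text{for all }l,\ v\in\mathcal V_l,\ S\subseteq\{1,\dots,w\}. \tag{7}$$
By enlarging $S$, it suffices to treat $|S|=p\ge n$. There are at most $(e/\theta)^p$ such sets. Condition on the earlier layers. For each set and each subspace, apply Lemma 2.2 to the corresponding restriction of $G_l$, or to its transpose, with $t^2=2(k+2)p\log(e/\theta)$. The total failure probability for this $p$ is at most $e^{-p}$. Summing over $p\ge n$ and over $l$ proves (7).

Take $S=\{1,\dots,w\}$ in (7). Since the ReLU is $1$-Lipschitz, induction on $l$ gives
$$\|\Delta_l(u)\|\lesssim\|u\|,\qquad\|J_lu\|\lesssim\|u\|. \tag{8}$$

### B.4. Solving the linearized equations

Define $B_l:U\to\mathbb R^m$ by $B_lu=(G_lJ_{l-1}u)_{T_l}$, and let $B=(B_1,\dots,B_k)$. By (7) and (8), $\|B_l\|\lesssim\sqrt n$. We claim that it is likely that $B$ has a right inverse $R$ with
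$$\|R\|\lesssim n^{-1/2}. \tag{9}$$

Put $U_0=U$, and define
$$U_l'=\{u\in U_{l-1}:J_{l-1}u\perp h_{l-1}(0)\},\qquad U_l=U_l'\cap\ker B_l.$$
All these spaces have dimension at least $n-k(m+1)\ge n/2$. Suppose inductively that $\|J_{l-1}u\|\ge4^{-(l-1)}\|u\|$ on $U_{l-1}$, which holds for $l=1$.

Condition on $G_1,\dots,G_{l-1}$ and on $z_l(0)$, with (b) satisfied. This determines $U_l'$, $T_l$ and $P_l$. The subspace $J_{l-1}U_l'\times\{0\}$ is orthogonal to $(h_{l-1}(0),\beta_l)$. In an orthonormal basis of this subspace, the restriction of $G_l$ is therefore still a standard Gaussian $w\times n'$ matrix, with $n/2\le n'\le n$. By Lemma 2.2, both of the following are likely.

- Its rows in $T_l$ have least singular value at least $\sqrt{n/2}-\sqrt m-\sqrt n/4\ge\sqrt n/4$.
- Its rows selected by $P_l$ have least singular value at least $\sqrt w/2-\sqrt n-\sqrt w/8\ge\sqrt w/4$.

The second bound continues the induction. The first gives a right inverse $R_l$ of $B_l$, with image in $U_{l-1}$ and $\|R_l\|\lesssim n^{-1/2}$.

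The block matrix $H=(B_jR_l)_{j,l}$ has identity blocks on its diagonal and zero blocks for $j<l$. All its blocks have norm $\lesssim1$. As $(H-I)^k=0$, we get $\|H^{-1}\|\lesssim1$. Thus $R=(R_1\ \cdots\ R_k)H^{-1}$ satisfies (9).

### B.5. The remainder and a fixed point

Assume that all the likely events above hold, and let $\|u\|\le\theta^{3/4}$. Fix $l$, and put
$$\delta=z_l(u)-z_l(0)=G_l\Delta_{l-1}(u),\qquad S=\{i:|\delta_i|\ge|z_l(0)_i|\}.$$
By (7) and (8), $\|\delta\|\lesssim\sqrt w\,\|u\|$. Every index in $S$ is either counted in (d) or satisfies $|\delta_i|\ge\sqrt\theta\,\nu_l/2$. Hence
$$|S|\le\sqrt\theta\,w+\frac{4\|\delta\|^2}{\theta\nu_l^2}\lesssim\sqrt\theta\,w.$$

The vector $\rho=z_l(u)^+-z_l(0)^+-P_l\delta$ is supported on $S$ and satisfies $|\rho_i|\le|\delta_i|$. So (7) and (8) give $\|\rho\|\lesssim\theta^{1/4}\sqrt w\,\|u\|$. We also have
$$e_0=0,\qquad e_l(u)=w^{-1/2}\big(\rho+P_lG_le_{l-1}(u)\big).$$
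Using (7) again, induction on $l$ yields $\|e_l(u)\|\lesssim\theta^{1/4}\|u\|$. The $l$-th block of $Z(u)-Z(0)-Bu$ is $(G_le_{l-1}(u))_{T_l}$, and therefore
$$\|Z(u)-Z(0)-Bu\|\lesssim\theta^{1/4}\sqrt n\,\|u\|. \tag{10}$$

Let $\mathcal B\subseteq\mathbb R^{km}$ be the closed ball of radius $2\|Z(0)\|$ about the origin. For $y\in\mathcal B$, (6) and (9) give $\|Ry\|\lesssim\theta$. Since $\theta^{1/4}(\log(e/\theta))^C\to0$ as $\theta\to0$, we can choose $\theta_0$, depending only on $k$, so that $\|Ry\|\le\theta^{3/4}$ and, by (9) and (10),
$$\|Z(Ry)-Z(0)-y\|\le\tfrac12\|y\|.$$

The continuous map $y\mapsto y-Z(Ry)$ then sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $y$, for which $Z(Ry)=0$. At least $m$ neurons of every hidden layer vanish at $x_0+Ry$. Both $m$ and $n$ are at least a positive multiple of $D$ depending only on $k$, which proves Proposition 3.5. ∎
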